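\documentclass[10pt]{article}
\usepackage[a4paper, total={6.5in, 8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\la}{\lesssim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\El}{E_{\mathrm{loc}}}

\title{Large data global existence for a logarithmically supercritical \\ wave equation, and polynomial bounds at the critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article we prove that the equation $\Box\phi+\phi^5\log(2+\phi^2)=0$ on $\R^{1+3}$ has a global smooth solution for arbitrary smooth data, removing the assumption of spherical symmetry from Tao's theorem \cite{Tao2007}. We localize the lightcone $L^\infty$ estimate so that it no longer involves the earlier size of the solution, and close it using energy fluxes carried over from the Einstein cylinder and from boosted frames. By patching together small cones, each viewed in its own rest frame, we also show that the spacetime $L^8$ norm of a solution of $\Box\phi+\phi^5=0$ is bounded by a power of its energy, improving the exponential bound of \cite{Tao2006}. The two results together give scattering for the supercritical equation.
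\end{abstract}

\section{Introduction}

The large data theory of the defocusing equation $\Box\phi+|\phi|^{p-1}\phi=0$ on $\R^{1+3}$ began with J\"orgens \cite{Jorgens1961}, who proved global existence for $p<5$. At the energy-critical power $p=5$ the same was shown by Rauch \cite{Rauch1981} for small energy, by Struwe \cite{Struwe1988} in spherical symmetry, and by Grillakis \cite{Grillakis1990} in general. Shatah and Struwe \cite{ShatahStruwe1994} treated finite energy data, and scattering and global spacetime bounds followed in \cite{BahouriShatah1998,BahouriGerard1999,Nakanishi1999}. Much less is known beyond the critical power. In 2007 Tao \cite{Tao2007} proved global regularity for
\begin{equation}\label{logeq}
\Box\phi+\phi^5\log(2+\phi^2)=0
\end{equation}
with \emph{spherically symmetric} data, and Shih \cite{Shih2013} raised the power of the logarithm to $4/3$ under the same assumption. Without symmetry, Roy \cite{Roy2009} treated the much weaker nonlinearity $\phi^5(\log\log(10+\phi^2))^c$ with $0<c<8/225$, and Colombo and Haffter \cite{ColomboHaffter2023} treated $p=5+\delta$ with $\delta$ depending on the size of the data. To our knowledge, global regularity for \eqref{logeq} with general data has remained open.

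The gap between the symmetric and general cases is already visible at the critical power. For spherically symmetric solutions of $\Box\phi+\phi^5=0$ with energy $E$, the Morawetz and radial Sobolev inequalities give $\iint\phi^8\la E^2$ \cite{GinibreSofferVelo1992}, and this is the estimate behind \cite{Tao2007}. For general solutions the best bound in terms of $E$ of which we are aware is Tao's \cite{Tao2006},
\[ \|\phi\|_{L^4_tL^{12}_x}\leq C(1+E)^{CE^{105/2}}. \]
Dodson \cite{Dodson2024} has obtained a spacetime bound by a different method, in terms of norms of the solution which the energy does not control.

Our method resembles one from gauge theory, from which we take the use of the Einstein cylinder. Eardley and Moncrief \cite{EardleyMoncrief1982} estimate a Yang--Mills--Higgs field at a point by writing it as an integral over the backward lightcone and bounding part of the integrand by the energy flux. Taujanskas \cite{Taujanskas2019} observed that such an estimate needs only the energy inside the cone. It may therefore be applied in a conformal frame chosen separately for each cone, and a number of cones independent of the size of the data may then be patched together. In this way he obtained large data solutions on the Einstein cylinder. The equation \eqref{logeq} is not conformally invariant, but the error in the energy identity on the cylinder has a good sign. Moreover, the freedom to change frame from cone to cone can be used to make the local energy \emph{small}.

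In this article we prove two results, neither of which assumes symmetry or smallness. The first (Theorems \ref{thm:global} and \ref{thm:scattering}) is that \eqref{logeq} has a global smooth solution for all smooth data, and that solutions with data in $(\dot H^1\cap\dot H^2)\times H^1$ are bounded and scatter. The second (Theorem \ref{thm:polynomial}) is that solutions of $\Box\phi+\phi^5=0$ satisfy
\[ \iint_{\R^{1+3}}\phi^8\,\d x\,\d t\leq C(1+E)^N \]
for absolute constants $C$ and $N$.

For the first result we examine the past of the earliest point at which $|\phi|$ reaches a large value. The normalized conformal energies $Q(2^{-j})$ at the scales $2^{-j}$ around this point are summable. We show that $|\phi|\leq 2^j$ at the point if $Q\log(2+\phi^2)$ is small on about $\log j$ consecutive scales starting at $2^{-j}$. Since $\sum(j\log j)^{-1}=\infty$, there are such blocks of scales on which $Q\ll1/j$, and it remains to see that $\log(2+\phi^2)\la j$ on them. On such a block the energy moves locally in a single null direction, so a boost makes it small, and the same lightcone estimate in the boosted frame gives the required bound. For the second result we use induction on the energy, which is due to Bourgain \cite{Bourgain1999} and was used for Klein--Gordon equations by Nakanishi \cite{Nakanishi1999}. Our inductive step lowers the energy by a fixed fraction rather than by a fixed amount.

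Several of the ingredients are borrowed. The pointwise approach is that of \cite{Jorgens1961,Rauch1981,Struwe1988,Grillakis1990}. The conformal energy goes back to Morawetz \cite{Morawetz1962} and Strauss \cite{Strauss1968}, and weighted fluxes through backward lightcones were used to prove decay by Yang \cite{Yang2022} and by Wei, Yang and Yu \cite{WeiYangYu2022}. Boosts were used to lower the energy of a solution by Kenig and Merle \cite{KenigMerle2008}, and a barely divergent series also concludes the argument in \cite{Tao2007}.

The article is organized in the following way. Sections \ref{sec:equation} and \ref{sec:conventions} introduce the equation, its conformal rescaling, and our notation. In Section \ref{sec:energy} we derive local energy estimates, and in Section \ref{sec:Linfty} localized $L^\infty$ estimates. Global existence is proved in Section \ref{sec:global}, the polynomial bound in Section \ref{sec:patching}, and scattering in Section \ref{sec:asymptotics}.

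\section{The Defocusing Wave Equation}\label{sec:equation}

On Minkowski space, with metric $\eta=\d t^2-\d x^2$ and $\Box=\partial_t^2-\Delta$, we consider real solutions of
\begin{equation}\label{eq}
\Box\phi+f(\phi)=0,\qquad f(\phi)=g(\phi)\phi^5.
\end{equation}
Throughout, $g$ is smooth, even, positive and non-decreasing on $[0,\infty)$, and for some constant $a$
\begin{equation}\label{hyp}
g(2s)\leq a\,g(s),\qquad g(s)\leq a\log(2+s^2).
\end{equation}
This covers both $g(s)=\log(2+s^2)$ and $g=1$. The potential $V(\phi)=\int_0^\phi f$ increases with $|\phi|$ and satisfies
\begin{equation}\label{potential}
\phi^6\la g(\phi)\phi^6\la V(\phi)\leq\tfrac16\phi f(\phi).
\end{equation}

We use the following classical facts \cite{Sogge2008}. Data $(\phi,\phi_t)|_{t=0}\in C_c^\infty\times C_c^\infty$ give a unique smooth solution on a maximal time interval, and if an endpoint of the interval is finite then $\phi$ is unbounded near it. Two smooth solutions whose data agree on a ball agree in its domain of dependence. Finally, if $\phi^{(0)}$ is the free wave with the same data as $\phi$, then for $t\geq0$
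\begin{equation}\label{kirchhoff}
\phi(t,x)=\phi^{(0)}(t,x)-\frac1{4\pi}\int_{|y|\leq t}f(\phi(t-|y|,x-y))\,\frac{\d y}{|y|}.
\end{equation}

The stress-energy tensor
\[ \mathbf T_{ab}=\partial_a\phi\,\partial_b\phi-\eta_{ab}\left(\tfrac12\partial^c\phi\,\partial_c\phi-V(\phi)\right) \]
is divergence-free, and for future causal vectors $X,Y$ it obeys
\begin{equation}\label{dominant}
\mathbf T(X,Y)\geq\eta(X,Y)V(\phi)\geq0.
\end{equation}
We write $e=\mathbf T(\partial_t,\partial_t)=\frac12\phi_t^2+\frac12|\nabla\phi|^2+V(\phi)$ for the energy density and $E=\int e\,\d x$ for the conserved energy. For a unit vector $\nu\in\R^3$ we put
\[ e_\nu=\mathbf T(\partial_t,\partial_t+\nu\cdot\nabla)=\tfrac12|\nabla\phi+\nu\phi_t|^2+V(\phi)\leq2e. \]

Now let $r=|x|$, $v_\pm=t\pm r$ and $\partial_\pm=\frac12(\partial_t\pm\partial_r)$. For each $\sigma>0$ the factor
\[ \Omega=2\sigma(\sigma^2+v_+^2)^{-1/2}(\sigma^2+v_-^2)^{-1/2} \]
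embeds Minkowski space in the Einstein cylinder $\R\times\mathbb S^3$, with metric $\hat\eta=\Omega^2\eta$. Up to a constant factor, the time translation of the cylinder is the future timelike field
\[ K=\sum_\pm(\sigma^2+v_\pm^2)\partial_\pm=(\sigma^2+t^2+r^2)\partial_t+2t\,x\cdot\nabla,\qquad K(\log\Omega)=-2t. \]
The rescaled field $\hat\phi=\Omega^{-1}\phi$ solves $\hat\Box\hat\phi+\hat\phi+\Omega^{-3}f(\Omega\hat\phi)=0$. Its stress-energy tensor $\hat{\mathbf T}$, formed with the potential $\frac12\hat\phi^2+\Omega^{-4}V(\Omega\hat\phi)$, therefore satisfies
\[ \hat\nabla^a\hat{\mathbf T}_{ab}=\Omega^{-4}(\phi f(\phi)-4V(\phi))\,\partial_b\log\Omega. \]
To express this on Minkowski space, put $\mathrm D_a\phi=\partial_a\phi-\phi\,\partial_a\log\Omega$ and
\[ \mathbf\Theta_{ab}=\Omega^2\hat{\mathbf T}_{ab}=\mathrm D_a\phi\,\mathrm D_b\phi-\eta_{ab}\left(\tfrac12\mathrm D^c\phi\,\mathrm D_c\phi-\tfrac12\Omega^2\phi^2-V(\phi)\right). \]
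Then \eqref{dominant} holds for $\mathbf\Theta$ as well, and since $K$ is Killing for $\hat\eta$,
\begin{equation}\label{divergence}
\partial^a(\mathbf\Theta_{ab}K^b)=-2t\,(\phi f(\phi)-4V(\phi)).
\end{equation}
By \eqref{potential}, the right-hand side is non-negative for $t\leq0$.

\section{Conventions and Notation}\label{sec:conventions}

Spacetime points are written $z=(t_z,x_z)$, and $B(x,R)$ is a closed ball in $\R^3$. The \emph{diamond} over $B(x_z,R)$ is
\[ D(z,R)=\{|t-t_z|+|x-x_z|\leq R\}, \]
and $D^-(R)=D(0,R)\cap\{t\leq0\}$. For $y\in\R^3$ we put $\hat y=(|y|,y)$ and $\omega=y/|y|$, so that the backward lightcone of $z$ consists of the points $z-\hat y$. The measure $\d y/|y|$ on the null vectors $\hat y$ is Lorentz invariant. The angular part of the gradient is denoted by $\slashed\nabla$.

The \emph{boost of strength $\lambda\geq1$ in the direction $\nu$} is the boost to the frame whose time axis is
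\begin{equation}\label{boost}
X=\tfrac\lambda2(\partial_t+\nu\cdot\nabla)+\tfrac1{2\lambda}(\partial_t-\nu\cdot\nabla).
\end{equation}
It preserves \eqref{eq}, and changes the quantity $|t|+|x|$ by a factor of at most $\lambda$.

Unless we say otherwise, $C$ and the constants implied by $\la$ depend only on $g$. We use Hardy's inequality in the two forms
\begin{equation}\label{hardy}
\int_{|x|\geq R}\frac{\phi^2}{|x|^2}\leq4\int_{|x|\geq R}|\nabla\phi|^2,\qquad
\int_{|x|\leq R}\frac{\phi^2}{|x|^2}\la\int_{|x|\leq R}|\nabla\phi|^2+\Big(\int_{|x|\leq R}\phi^6\Big)^{1/3},
\end{equation}
the first for $R\geq0$ and compactly supported $\phi$.

\section{Local Energy Estimates}\label{sec:energy}

\subsection{Fluxes Through Achronal Surfaces}

Let $h$ be a $1$-Lipschitz function on $B=B(0,R)$ which vanishes on $\partial B$, and put $n_h=\partial_t+\nabla h\cdot\nabla$, a future causal vector. For a solution which is smooth between $\{t=0\}$ and the graph of $h$, the divergence theorem gives
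\begin{align}
\int_B\mathbf T(X,n_h)(h(x),x)\,\d x&=\int_B\mathbf T(X,\partial_t)(0,x)\,\d x&&\text{for constant }X,\label{fluxT}\\
\int_B\mathbf\Theta(K,n_h)(h(x),x)\,\d x&\leq\int_B\mathbf\Theta(K,\partial_t)(0,x)\,\d x&&\text{if }h\leq0.\label{fluxK}
\end{align}
If a spacelike hyperplane or a backward lightcone is the graph of $h_0$, then its intersection with $D(0,R)$ lies in the graph of $h=\max(\min(h_0,R-|x|),|x|-R)$. When $X$ is future causal all the integrands are non-negative, so the right-hand sides bound the fluxes through this intersection. In particular, by \eqref{dominant}, the integral of $V(\phi)\,\d x$ over a piece of backward lightcone in $D(0,R)$ is at most the energy in $B$.

\begin{definition}
The \emph{local energy} and the \emph{local conformal energy} of the origin at scale $\tau>0$ are
\[ \El(\tau)=\int_{|x|\leq10\tau}e(0,x)\,\d x,\qquad Q(\tau)=\frac1{\tau^2}\int_{|x|\leq10\tau}\left(|x|^2e+\phi^2\right)(0,x)\,\d x. \]
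\end{definition}

Clearly $Q(\tau')\leq4Q(\tau)$ for $\tau/2\leq\tau'\leq\tau$. Summing a geometric series under the integral and using \eqref{hardy}, we also find
\begin{equation}\label{summable}
\sum_{i\geq0}Q(2^{-i}\tau)\la\El(\tau)+\El(\tau)^{1/3},\qquad\sum_{i\in\mathbb Z}Q(2^{i}\tau)\la E,
\end{equation}
the latter for compactly supported data.

\subsection{Transport from the Einstein Cylinder}

\begin{lemma}\label{lem:conformal}
Let $\phi$ be a smooth solution on $D^-(10\tau)$. Let $z$ be a point with $t_z=-\tau$ and $|x_z|\leq3\tau$, and put $\xi=x_z/t_z$. Then
\begin{align}
\int_{|x|\leq9\tau}V(\phi(-\tau,x))\,\d x&\la Q(\tau),\label{slice}\\
\int_{|y|\leq2\tau}|\omega-\xi|^2\,V(\phi(z-\hat y))\,\d y&\la Q(\tau).\label{weighted}
\end{align}
Moreover, there is a unit vector $\nu$ such that for $0<\theta\leq1$
\begin{equation}\label{null}
\int_{B(x_z,\theta\tau)}e_\nu(-\tau,x)\,\d x\la Q(\tau)+Q(\tau)^{1/3}+\theta^2\El(\tau).
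\end{equation}
\end{lemma}

\begin{proof}
One has
\[ \mathbf\Theta(K,\partial_t)=\sum_\pm(\sigma^2+v_\pm^2)(\mathrm D_\pm\phi)^2+(\sigma^2+t^2+r^2)\left(\tfrac12|\slashed\nabla\phi|^2+\tfrac12\Omega^2\phi^2+V(\phi)\right), \]
where $(\sigma^2+v_\pm^2)^{1/2}|\mathrm D_\pm\phi-\partial_\pm\phi|\leq|\phi|$. At $t=0$ we have $(\sigma^2+r^2)\Omega^2\leq4$, and so $\mathbf\Theta(K,\partial_t)\la(\sigma^2+r^2)e+\phi^2$. With $R=10\tau$ the right-hand side of \eqref{fluxK} is therefore $\la\tau^2Q(\tau)+\sigma^2\El(\tau)$. In each application below we let $\sigma\to0$.

Applying \eqref{fluxK} to the slice $t=-\tau$ gives \eqref{slice}. On the backward lightcone of $z$ we have $n_h=\partial_t+\omega\cdot\nabla$, and at the point $(t,x)=z-\hat y$
\[ \eta(K,n_h)=\sigma^2+|x-t\omega|^2=\sigma^2+|x_z-t_z\omega|^2\geq\tau^2|\omega-\xi|^2. \]
The part $|y|\leq2\tau$ of the cone lies in $D^-(10\tau)$, so \eqref{weighted} follows from \eqref{fluxK} and \eqref{dominant}.

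For \eqref{null}, note that
\[ |t\nabla\phi+x\phi_t|^2+|t\phi_t+x\cdot\nabla\phi|^2=t^2|\slashed\nabla\phi|^2+2\sum_\pm(v_\pm\partial_\pm\phi)^2\la\mathbf\Theta(K,\partial_t)+\phi^2. \]
On $\{t=-\tau,\ |x|\leq9\tau\}$ the integral of $\phi^2$ is $\la\tau^2Q(\tau)^{1/3}$, by H\"older's inequality and \eqref{slice}. On $B(x_z,\theta\tau)$ we have $|x/t-\xi|\leq\theta$, and the energy in this ball is at most $\El(\tau)$. Hence the integral of $|\nabla\phi+\xi\phi_t|^2+|\phi_t+\xi\cdot\nabla\phi|^2$ over the ball is bounded by the right-hand side of \eqref{null}. Choose $\nu$ with $\xi=|\xi|\nu$. Then $|\nu-\xi|\leq|1-|\xi|^2|$, while
\[ (1-|\xi|^2)\phi_t=(\phi_t+\xi\cdot\nabla\phi)-\xi\cdot(\nabla\phi+\xi\phi_t). \]
The same bound thus holds for $|\nabla\phi+\nu\phi_t|^2$, and \eqref{slice} takes care of $V(\phi)$.
\end{proof}

By time reflection, \eqref{slice} and \eqref{null} also hold at $t=\tau$ for solutions on the upper half of the diamond.

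\section{Localized \texorpdfstring{$L^\infty$}{L-infinity} Estimates}\label{sec:Linfty}

\subsection{Localization of the Integral Representation}

Put
\[ I_\rho(z)=\frac1{4\pi}\int_{|y|\leq\rho}|f(\phi(z-\hat y))|\,\frac{\d y}{|y|}. \]
We first show that the rest of the lightcone in \eqref{kirchhoff} is controlled by the energy, however large $\phi$ may have been there.

\begin{lemma}\label{lem:localization}
Let $\phi$ be a smooth solution on $[0,T)\times\R^3$ with compactly supported data, energy at most $E$, and $|\phi^{(0)}|\leq A$. There exist $t_1,\rho_0>0$, depending only on $g$, $E$ and $A$, such that $|\phi|\leq A+1$ for $t\leq t_1$, and
\begin{equation}\label{local}
|\phi(z)|\leq\rho^{-1/2}\log(1/\rho)+I_\rho(z)
\end{equation}
whenever $t_1/2\leq t_z<T$ and $0<\rho\leq\rho_0$. For the same $z$ and $\rho$, the inequality \eqref{local} remains true if $I_\rho$ is computed in a frame boosted with strength $\lambda\leq\log(1/\rho)$.
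\end{lemma}

\begin{proof}
The first claim follows from \eqref{kirchhoff} and continuity if $t_1^2f(A+1)\leq1$. Let $0<s\leq\min(1/2,t_z)$. Where $|\phi|\leq s^{-1/2}$ we have $|f(\phi)|\la(\log(1/s))^{1/6}V(\phi)^{5/6}$, and elsewhere $|f(\phi)|\la s^{1/2}V(\phi)$. Since $\int_{|y|\leq t_z}V(\phi(z-\hat y))\,\d y\leq E$, H\"older's inequality gives
\[ \int_{s\leq|y|\leq t_z}|f(\phi(z-\hat y))|\,\frac{\d y}{|y|}\la(\log(1/s))^{1/6}E^{5/6}s^{-1/2}+Es^{-1/2}. \]
Take $s=\rho/\lambda$, where $1\leq\lambda\leq\log(1/\rho)$. The right-hand side is then $\la(1+E)\rho^{-1/2}(\log(1/\rho))^{2/3}$, so for small $\rho_0$ the formula \eqref{kirchhoff} gives
\[ |\phi(z)|\leq\rho^{-1/2}\log(1/\rho)+I_{\rho/\lambda}(z). \]
The piece of the cone of height $\rho$ in the boosted frame contains the piece $|y|\leq\rho/\lambda$. It is contained in the piece $|y|\leq\lambda\rho$, which lies in $t\geq0$ for small $\rho_0$. The lemma follows from the invariance of $\d y/|y|$.
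\end{proof}

\subsection{The Lightcone Integral}

We estimate $I_\rho(z)$ in two different ways, according to whether the distance from $z$ is smaller or larger than $|t_z|$.

\begin{lemma}\label{lem:cone}
Let $\phi$ be a smooth solution on $D^-(10\tau)$, let $G>0$, and put $\kappa=G\El(\tau)Q(\tau)$.
\begin{enumerate}
\item[(i)] Suppose that $t_z=-\tau$, $|x_z|\leq\tau$ and $\rho\leq2\tau$. If $|\phi|\leq M$ and $g(\phi)\leq G$ at the points $z-\hat y$ with $|y|\leq\rho$, then
\[ I_\rho(z)\la\kappa^{1/3}M. \]
\item[(ii)] If $B\subset B(0,\tau)$ is a ball on which $g(\phi(-\tau,\cdot))\leq G$, then at time $-\tau$
\[ \int_{\partial B}g(\phi)\phi^4\,\d S\la\kappa^{1/3}+\kappa^{1/2}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\El=\El(\tau)$ and $Q=Q(\tau)$. We may assume that $\El$, $Q$ and $M$ are positive, as otherwise the integrals vanish.

(i) Put $w=(Q/\El)^{1/2}$, $m=(Q\El)^{1/2}$ and $W(\omega)=w+|\omega-\xi|^2/w$. By \eqref{fluxT} and \eqref{weighted},
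\[ \int_{|y|\leq\rho}W\,V(\phi(z-\hat y))\,\d y\la m. \]
The set $\{\omega\in\mathbb S^2:|\omega-\xi|\leq s\}$ has area $\la s^2$, so a dyadic decomposition in $|\omega-\xi|/w$ gives $\int_{\mathbb S^2}W^{-2}\,\d\omega\la1$. We split $I_\rho(z)$ at $|y|=\mu/W(\omega)$, where $\mu>0$. The inner part is
\[ \la GM^5\mu^2\int_{\mathbb S^2}W^{-2}\,\d\omega\la GM^5\mu^2. \]
Since $|f(\phi)|^{6/5}\la G^{1/5}V(\phi)$, the outer part is
\[ \la\Big(\int_{|y|\leq\rho}W|f(\phi)|^{6/5}\,\d y\Big)^{5/6}\Big(\int_{|y|\geq\mu/W}W^{-5}|y|^{-6}\,\d y\Big)^{1/6}\la G^{1/6}m^{5/6}\mu^{-1/2}. \]
For $\mu=(m/G)^{1/3}M^{-2}$ both bounds equal $G^{1/3}m^{2/3}M=\kappa^{1/3}M$.

(ii) Let $B=B(x_0,s)$ and $H(\phi)=\int_0^{|\phi|}g(b)b^3\,\d b$, which is comparable to $g(\phi)\phi^4$ by \eqref{hyp}. Integrating the divergence of $(x-x_0)H(\phi)$ over $B$ and using H\"older's inequality, we get
\[ \int_{\partial B}H(\phi)\,\d S\la\int_B\left(s^{-1}g(\phi)\phi^4+g(\phi)|\phi|^3|\nabla\phi|\right)\la G^{1/3}\Big(\int_BV\Big)^{2/3}+\Big(G\El\int_BV\Big)^{1/2}. \]
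Finally $\int_BV\la\min(\El,Q)$, by \eqref{fluxT} and \eqref{slice}.
\end{proof}

\subsection{A Bound at the Vertex}

For an integer $j\geq2$ we write $n(j)=\lceil6\log_2j\rceil$.

\begin{proposition}\label{prop:vertex}
There exist $c_0,j_0>0$, depending only on $g$, with the following property. Let $j\geq j_0$ and $n=n(j)$, let $\phi$ be a smooth solution on $D^-(10\cdot2^{-j})$, and let $\Gamma=\{|x|\leq-t\leq2^{-j}\}$. Suppose that
\begin{enumerate}
\item[(a)] the inequality \eqref{local} holds for $z\in\Gamma$ and $0<\rho\leq2^{-j}$;
\item[(b)] $g(\phi)\leq G$ on $\Gamma\cap\{t\leq-2^{-j-n}\}$;
\item[(c)] $G\El(2^{-j})Q(2^{-i})\leq c_0$ for all integers $j\leq i\leq j+n$.
\end{enumerate}
Then $|\phi(0,0)|\leq2^j$.
\end{proposition}

\begin{proof}
Put $\tau_0=2^{-j}$ and $\tau_*=2^{-j-n}$. By (c), the number $\kappa$ of Lemma \ref{lem:cone} is at most $4c_0$ for every $\tau\in[\tau_*,\tau_0]$, and we take $c_0\leq1$. Consider the barrier
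\[ b(t)=\frac{6j\,\tau_0^{3/4}}{(t+\tau_0)(\tau_*-t)^{1/4}},\qquad-\tau_0<t\leq0. \]
As $b(0)=6j\,2^{j/2+n/4}\leq2^j$ for large $j$, it suffices to prove that $|\phi|<b$ on $\Gamma\cap\{t>-\tau_0\}$.

Suppose not. Since $b\to\infty$ as $t\downarrow-\tau_0$, there is an earliest point $z\in\Gamma$ with $|\phi(z)|=b(t_z)=:\beta$. Put $\rho=(t_z+\tau_0)/2$ and $s_0=\tau_*+|t_z|$. The points $z-\hat y$ with $|y|\leq\rho$ lie in $\Gamma$, and
\begin{equation}\label{barrier}
|\phi(z-\hat y)|\leq b(t_z-|y|)\leq2\beta\Big(\frac{s_0}{s_0+|y|}\Big)^{1/4}.
\end{equation}
The function $\rho^{1/2}\log(1/\rho)$ increases on $(0,\tau_0]$, and $s_0\leq2\tau_0$, so
\[ \rho^{-1/2}\log(1/\rho)\leq j\tau_0^{1/2}\rho^{-1}\leq\beta/2. \]
By (a), we obtain a contradiction if we show that $I_\rho(z)<\beta/2$.

Consider first the part $|y|\leq\min(\rho,s_0)$ of the integral. If $|t_z|\geq\tau_*$, then $s_0\leq2|t_z|$, and by (b), \eqref{barrier} and Lemma \ref{lem:cone}(i) this part is $\la c_0^{1/3}\beta$. If $|t_z|<\tau_*$, then $s_0\leq2\tau_*$ and $\beta\leq2b(0)\leq2^{j+1}$. In that case this part is
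\[ \la g(2\beta)\beta^5\tau_*^2\la j\,b(0)^4\tau_*^2\,\beta\la j^52^{-n}\beta\leq\beta/j. \]

Now let $s_0<s\leq\rho$. The number $\tau=|t_z|+s$ lies in $[\tau_*,\tau_0]$, and $B(x_z,s)\subset B(0,\tau)$. By (b), \eqref{barrier} and Lemma \ref{lem:cone}(ii), the remaining part of $I_\rho(z)$, if there is one, is
\[ \la\beta\int_{s_0}^{\rho}\Big(\frac{s_0}s\Big)^{1/4}\Big(\int_{\partial B(x_z,s)}(g(\phi)\phi^4)(t_z-s,\cdot)\,\d S\Big)\frac{\d s}s\la c_0^{1/3}\beta. \]
Altogether $I_\rho(z)\la(c_0^{1/3}+j^{-1})\beta$, which is less than $\beta/2$ for small $c_0$ and large $j_0$.
\end{proof}

\section{Global Existence}\label{sec:global}

Let $\phi$ be as in Lemma \ref{lem:localization}. In this section constants may depend on $E$ and $A$ as well as on $g$, but not on $T$. Suppose that $|\phi|$ attains the value $2^k$, where $k$ is a large integer. Choose an earliest point at which it does so. Its time coordinate exceeds $t_1$. After translating this point to the origin, $\phi$ is smooth for $-t_1\leq t\leq0$, with
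\begin{equation}\label{record}
|\phi(0,0)|=2^k,\qquad|\phi|\leq2^k\quad\text{for }t\leq0,
\end{equation}
and \eqref{local} holds for $-t_1/2\leq t_z\leq0$. We shall see that this is impossible for large $k$.

\subsection{Estimates in a Boosted Frame}

To use Proposition \ref{prop:vertex} at scales with $j\ll k$, we need a better bound for $g(\phi)$ than the one given by \eqref{record}.

\begin{lemma}\label{lem:boost}
Let $k$ be sufficiently large and let $j$ be an integer with $(\log k)^7\leq j<k$. If $Q(2^{-i})\leq1/j$ for $j-1\leq i\leq j+n(j)$, then
\[ |\phi|\leq2^{4j}\quad\text{on}\quad\{|x|\leq-t,\ -2^{-j}\leq t\leq-2^{-j-n(j)}\}. \]
\end{lemma}

\begin{proof}
We prove the stronger statement that $|\phi|<(t+2^{1-j})^{-4}$ on $\{|x|\leq-t,\ -2^{1-j}<t\leq-2^{-j-n(j)}\}$. If this fails, let $z$ be an earliest point of this set at which equality holds, and define the real number $l$ by $t_z+2^{1-j}=2^{-l}$. Then
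\begin{equation}\label{level}
|\phi(z)|=2^{4l},\qquad j-1\leq l\leq k,
\end{equation}
where the upper bound on $l$ comes from \eqref{record}. In the part of the causal past of $z$ where $t\geq t_z-2^{-l-1}$ we have $|\phi|\leq2^{4l+4}$, and hence
\begin{equation}\label{coupling}
g(\phi)\la l.
\end{equation}

Put $\tau=|t_z|$ and $\lambda=j^{1/6}$. Since $Q(\tau)\leq4/j$, the estimate \eqref{null} with $\theta=1/\lambda$ provides a direction $\nu$ such that
\[ \int_{B(x_z,\tau/\lambda)}e_\nu(t_z,x)\,\d x\la\lambda^{-2}. \]
We pass to the frame with origin $z$ which is boosted with strength $\lambda$ in the direction $\nu$, and mark the quantities of this frame with primes. Its time axis \eqref{boost} satisfies $\mathbf T(X,\partial_t)\leq\lambda e_\nu+\lambda^{-1}e$. The primed diamond of radius $10\tau'$, where $\tau'=\tau/(10\lambda^2)$, lies in $D(z,\tau/\lambda)$, on which $\phi$ is smooth. Applying \eqref{fluxT} to the hyperplane $t'=0$, and then \eqref{summable}, we find
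\begin{equation}\label{boosted}
\El'(\tau')\la j^{-1/6},\qquad\sum_{i\geq2l}Q'(2^{-i})\la1.
\end{equation}
Here we have used $2^{-2l}\leq2^{2-2j}\leq\tau'$, which holds for large $k$.

There are $\gtrsim l/\log l$ disjoint blocks of integers $[j',j'+n(j')]$ with $2l\leq j'\leq3l$. By \eqref{boosted}, on one of them $Q'(2^{-i})\la(\log l)/l$ throughout. We check the hypotheses of Proposition \ref{prop:vertex} for this $j'$ in the primed frame. The cone $\Gamma'$ lies in the causal past of $z$, and on it $t\geq t_z-2\lambda\,2^{-2l}\geq t_z-2^{-l-1}$. Thus (b) holds with $G\la l$, by \eqref{coupling}. Hypothesis (a) holds by Lemma \ref{lem:localization}, because $\lambda\leq\log(1/\rho)$ for $\rho\leq2^{-2l}$. Finally, on the chosen block,
\[ G\,\El'(2^{-j'})\,Q'(2^{-i})\la j^{-1/6}\log l\leq(\log k)^{-1/6}, \]
so (c) holds for large $k$. We conclude that $|\phi(z)|\leq2^{j'}\leq2^{3l}$, which contradicts \eqref{level}.
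\end{proof}

\subsection{The A Priori Bound}

\begin{theorem}\label{thm:global}
Let $g$ be as in Section \ref{sec:equation}, for example $g(s)=\log(2+s^2)$. For arbitrary data in $C^\infty(\R^3)\times C^\infty(\R^3)$, the equation \eqref{eq} has a unique solution $\phi\in C^\infty(\R^{1+3})$. If the data are compactly supported, with energy at most $E$ and $|\phi^{(0)}|\leq A$, then
\[ \|\phi\|_{L^\infty(\R^{1+3})}\leq C(g,E,A). \]
\end{theorem}

\begin{proof}
Take compactly supported data and suppose that \eqref{record} holds. By \eqref{hyp}, we may fix $c\in(0,1]$ such that $cE\,g(2^{4j})/j\leq c_0$ for all $j\geq1$. We claim that for large $k$ there is an integer $j$ with $(\log k)^7\leq j<k$ and
\begin{equation}\label{block}
Q(2^{-i})\leq c/j\quad\text{for}\quad j-1\leq i\leq j+n(j).
\end{equation}
If there were not, then summing over all $j$ in this range would give
\[ \sum_j\frac c{j\,n(j)}\leq\sum_j\frac1{n(j)}\sum_{i=j-1}^{j+n(j)}Q(2^{-i})\la\sum_iQ(2^{-i})\la1. \]
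The second inequality holds because each $i$ occurs for $\la\log i$ values of $j$, all of which have $n(j)\gtrsim\log i$, and the third is \eqref{summable}. But the left-hand side is comparable to $\log\log k$ as $k\to\infty$. This proves the claim.

Let $j$ satisfy \eqref{block}. By Lemma \ref{lem:boost}, hypothesis (b) of Proposition \ref{prop:vertex} holds with $G=g(2^{4j})$. Hypothesis (c) holds by the choice of $c$, and (a) by Lemma \ref{lem:localization}. Hence $|\phi(0,0)|\leq2^j<2^k$, contrary to \eqref{record}.

There is therefore an integer $k=k(g,E,A)$ such that $|\phi|<2^k$ on $[0,T)\times\R^3$. By the continuation criterion and time reflection, the solution is global and obeys this bound everywhere. For general smooth data we multiply the data by cutoffs equal to $1$ on $B(0,R)$. The resulting solutions agree on the diamonds $D(0,R)$ as $R$ increases, and define the required solution.
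\end{proof}

\begin{remark}
The proof uses the divergence of $\sum(j\log j)^{-1}$, and does not cover $g(s)=\log^c(2+s^2)$ with $c>1$. In particular we do not remove the symmetry assumption from \cite{Shih2013} in the range $1<c\leq4/3$.
\end{remark}

\section{Patching at the Critical Power}\label{sec:patching}

In this section we assume that $g$ is bounded, the main case being $g=1$. All solutions are smooth with compactly supported data, and hence global by Theorem \ref{thm:global}. Define
\[ S(E)=\sup\Big\{\iint_{\R^{1+3}}\phi^8\ :\ \phi\text{ is a solution with energy at most }E\Big\}\in[0,\infty]. \]
We use the Strichartz estimate \cite{Sogge2008}: for any interval $J$ and $t_0\in J$,
\begin{equation}\label{strichartz}
\|\psi\|_{L^8(J\times\R^3)}+\|\psi\|_{L^4(J;L^{12})}\la\|\nabla_{t,x}\psi(t_0)\|_{L^2}+\|\Box\psi\|_{L^1(J;L^2)}.
\end{equation}

\subsection{Rest Frames and Regions of Small Potential Energy}

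\begin{lemma}\label{lem:rest}
Let $\psi$ be a solution with energy $E$, let $\nu$ be a unit vector, and put $E_\nu=\int e_\nu\,\d x$. Then $\iint\psi^8\leq S\big((2EE_\nu)^{1/2}\big)$.
\end{lemma}

\begin{proof}
Let $\psi\neq0$ and let $P=-\int\psi_t\nabla\psi\,\d x$ be its momentum. We have $E-\nu'\cdot P=E_{\nu'}>0$ for every unit vector $\nu'$, so $0<E-|P|\leq E_\nu$. The support of $\psi$ meets each spacelike hyperplane in a compact set. Boosts of $\psi$ are therefore solutions with compactly supported data, and by the divergence theorem $(E,P)$ transforms as a four-vector. In the frame in which the momentum vanishes, the energy is $(E^2-|P|^2)^{1/2}\leq(2EE_\nu)^{1/2}$. The integral of $\psi^8$ is the same in every frame.
\end{proof}

\begin{lemma}\label{lem:quiet}
There exists $c_1>0$, depending only on $g$, with the following property. Let $\phi$ have energy $E>0$, and let $\Delta=\{t_a\leq t\leq t_b,\ |x|\leq t+R\}$, where $t_a\geq0$ and $0<R\leq\infty$. If $\int\phi^6\,\d x\leq c_1E^{-9}$ on every time slice of $\Delta$, then $\iint_\Delta\phi^8\la E^4$.
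\end{lemma}

\begin{proof}
On $\Delta$, the field $\phi$ agrees with the solution of $\Box\psi=-\mathbf 1_\Delta f(\phi)$ which has the same data as $\phi$ at $t=t_b$. Let $Y(s)$ be the sum of the $L^8$ and $L^4_tL^{12}_x$ norms of $\phi$ on $\Delta\cap\{t\geq s\}$. Since $\|\phi^5\|_{L^2}\leq\|\phi\|_{L^6}\|\phi\|_{L^{12}}^4$, the estimate \eqref{strichartz} gives
\[ Y(s)\la E^{1/2}+c_1^{1/6}E^{-3/2}Y(s)^4. \]
The function $Y$ is continuous and $Y(t_b)=0$, so $Y(t_a)\la E^{1/2}$ if $c_1$ is small.
\end{proof}

As $\int\phi^6\la E$, Lemma \ref{lem:quiet} with $R=\infty$ applies to every solution of small energy, in both time directions. We may thus fix $E_0>0$, depending only on $g$, such that $S(2E_0)\leq1$.

\subsection{Induction on the Energy}

\begin{theorem}\label{thm:polynomial}
If $g$ is bounded, there exists $N$, depending only on $g$, such that
\begin{equation}\label{poly}
S(E)\leq\max(1,E/E_0)^N\quad\text{for all }E\geq0.
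\end{equation}
In particular, solutions of $\Box\phi+\phi^5=0$ satisfy $\iint\phi^8\leq C(1+E)^N$ with absolute constants $C$ and $N$.
\end{theorem}

\begin{proof}
We shall choose first a small $\delta\in(0,1/4]$ and then a large $N$, both depending only on $g$. Implied constants will not depend on either. Let $\phi$ have energy $E>2E_0$, put $Z=E/E_0>2$, and assume \eqref{poly} for all energies up to $(1-\delta/2)E$. We prove that
\begin{equation}\label{step}
\iint_{J\times\R^3}\phi^8\leq Z^N
\end{equation}
for every compact interval $J$. By induction on $n$, this gives \eqref{poly} for $E\leq2E_0(1-\delta/2)^{-n}$, and hence the theorem.

The energy density is bounded and compactly supported on $J\times\R^3$. We can therefore find $R>0$ such that at some time in $J$ a ball of radius $R$ contains energy at least $(1-\delta)E$, while no ball of radius $R/2$ does so at any time in $J$. Translate so that the first ball is $B(0,R)$ at time $0\in J$. By \eqref{hardy}, at $t=0$ we have
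\begin{equation}\label{concentration}
\int_{\R^3}\Big(e+\frac{\phi^2}{|x|^2}\Big)\leq9E,\qquad\int_{|x|\geq R}\Big(e+\frac{\phi^2}{|x|^2}\Big)\leq9\delta E.
\end{equation}
Put $\tau_i=2^i\delta^{-1/2}R$. We cover $J\times\R^3$ by the exterior $\{|x|\geq|t|+2R\}$, the core
\[ \Delta_0=\{t\in J,\ |t|\leq\tau_0,\ |x|\leq|t|+2R\}, \]
and the slabs
\[ \Delta_i=\{t\in J,\ \tau_i/2\leq|t|\leq\tau_i,\ |x|\leq|t|+2R\},\qquad i\geq1. \]
On the slabs $|x|\leq2|t|$. Given a time $t$ and a smooth function $0\leq\chi(x)\leq1$, we call the solution with data $(\chi\phi(t),\chi\phi_t(t))$ at time $t$ a \emph{truncation} of $\phi$. It agrees with $\phi$ in the domain of dependence of $\{\chi=1\}$.

\emph{The exterior.} Truncate at $t=0$, with $\chi=0$ on $B(0,R)$, $\chi=1$ outside $B(0,2R)$, and $|\nabla\chi|\la1/R$. By \eqref{concentration} the truncation has energy $\la\delta E$, which is at most $E/2$ for small $\delta$. The exterior thus contributes at most
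\begin{equation}\label{ext}
S(E/2)\leq2^{-N}Z^N.
\end{equation}

\emph{The quiet slabs.} Define $\theta_i\geq0$ by $Q(\tau_i)=\theta_i^6E$. By \eqref{summable} and \eqref{concentration},
\begin{equation}\label{theta}
\sum_{i\geq1}\theta_i^6\la1,\qquad\theta_i^6\la(R/\tau_i)^2+\delta\la\delta.
\end{equation}
Call $\Delta_i$ quiet if $\theta_i^6\leq c_2E^{-10}$, and active otherwise. By \eqref{slice}, we may choose $c_2=c_2(g)>0$ so that the time slices of quiet slabs satisfy the hypothesis of Lemma \ref{lem:quiet}. There are $\la E^{10}$ active slabs. Joining consecutive quiet slabs therefore produces $\la Z^{10}$ regions of the type considered in that lemma, or their time reflections. The quiet slabs contribute
\begin{equation}\label{quiet}
\la Z^{14}.
\end{equation}

\emph{The active slabs.} We may assume that $\theta_i\leq1$. Cover an active slab $\Delta_i$ by $\la\theta_i^{-4}$ diamonds $D(z,\theta_i\tau_i/4)$ with $z\in\Delta_i$. For each of them let $\psi$ be a truncation at time $t_z$, with $\chi=1$ on $B(x_z,\theta_i\tau_i/4)$, $\chi=0$ outside $B(x_z,\theta_i\tau_i/2)$, and $|\nabla\chi|\la(\theta_i\tau_i)^{-1}$. By H\"older's inequality, \eqref{slice}, and $E>2E_0$,
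\[ \int|\nabla\chi|^2\phi^2\,\d x\la(\theta_i^6E)^{1/3}\la\theta_i^2E. \]
Hence $\psi$ has energy $\la E$, and by \eqref{null} it has $E_\nu\la\theta_i^2E$ for a suitable $\nu$. Lemma \ref{lem:rest} now bounds the integral of $\phi^8$ over the diamond by $S(C_1\theta_iE)$, where $C_1$ depends only on $g$.

We fix $\delta$ so small that, in addition to the earlier requirements, \eqref{theta} implies $C_1\theta_i\leq1/2$. The inductive hypothesis then applies, and for $N\geq10$ the active slabs contribute
\begin{equation}\label{active}
\la\sum_{\text{active}}\theta_i^{-4}\left(1+(C_1\theta_iZ)^N\right)\la\sum_{\text{active}}\theta_i^6\left(\theta_i^{-10}+2^{-N}Z^N\right)\la Z^{17}+2^{-N}Z^N.
\end{equation}

\emph{The core.} For large $L$ and $z\in\Delta_0$, truncate at time $t_z$ with a logarithmic cutoff: $\chi=1$ on $B(x_z,R/L)$, $\chi=0$ outside $B(x_z,R/2)$, and $|\nabla\chi|\la(|x-x_z|\log L)^{-1}$. By the choice of $R$ and Hardy's inequality, the square root of the energy of the truncation is at most
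\[ \left((1-\delta)^{1/2}+C/\log L\right)E^{1/2}. \]
We fix $L=L(\delta)$ so that this energy is at most $(1-\delta/2)E$. The core can be covered by $N_0$ diamonds $D(z,R/L)$ with $z\in\Delta_0$, where $N_0$ depends only on $\delta$. It therefore contributes at most
\begin{equation}\label{core}
N_0(1-\delta/2)^NZ^N.
\end{equation}

Add \eqref{ext}, \eqref{quiet}, \eqref{active} and \eqref{core}. Since $Z>2$, for $N\geq17$ we obtain
\[ \iint_{J\times\R^3}\phi^8\leq\left(C2^{-N}+N_0(1-\delta/2)^N\right)Z^N. \]
The numbers $C$, $N_0$ and $\delta$ depend neither on $E$ nor on $N$, so \eqref{step} holds for large $N$.
\end{proof}

\begin{remark}
Placing many copies of fixed data far apart shows that $S(E)\gtrsim E$ for large $E$, so the true growth of $S$ is polynomial. The exponent produced by our proof is large, and we do not determine the best one.
\end{remark}

\section{Asymptotics}\label{sec:asymptotics}

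\subsection{The Critical Equation}

Let $g$ still be bounded. By H\"older's inequality, $\|\phi^5\|_{L^1_tL^2_x}\leq\|\phi\|_{L^8}^2\|\phi\|_{L^4_tL^{12}_x}^3$. On an interval on which $E\|\phi\|_{L^8}^2$ is at most a small constant, \eqref{strichartz} and continuity therefore give $\|\phi\|_{L^4_tL^{12}_x}\la E^{1/2}$. The time axis splits into $\la1+E^4S(E)$ such intervals, so Theorem \ref{thm:polynomial} yields
\begin{equation}\label{L4L12}
\|\phi\|_{L^4(\R;L^{12})}^4\la(1+E)^{N+6}.
\end{equation}
For $g=1$ this is a polynomial bound for the norm considered in \cite{Tao2006}.

If $|f'(s)|\la s^4$, as is the case for $g=1$, then the energy inequality and the embedding $\dot H^1\subset L^6$ show that two solutions satisfy
\begin{equation}\label{difference}
\sup_t\|\nabla_{t,x}(\phi-\psi)(t)\|_{L^2}\leq\|\nabla_{t,x}(\phi-\psi)(0)\|_{L^2}\exp\left(C\|\phi\|_{L^4_tL^{12}_x}^4+C\|\psi\|_{L^4_tL^{12}_x}^4\right).
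\end{equation}
By approximation of the data and Fatou's lemma, Theorem \ref{thm:polynomial} and \eqref{L4L12} thus hold for all the finite energy solutions of $\Box\phi+\phi^5=0$ constructed in \cite{ShatahStruwe1994}.

\subsection{The Supercritical Equation}

We return to a general $g$ as in Section \ref{sec:equation}, and write $\mathcal H=(\dot H^1\cap\dot H^2)(\R^3)\times H^1(\R^3)$.

\begin{theorem}\label{thm:scattering}
For all data in $\mathcal H$ the equation \eqref{eq}, and in particular \eqref{logeq}, has a unique solution with $(\phi,\phi_t)\in C(\R;\mathcal H)$. The quantity
\[ \sup_t\|(\phi,\phi_t)(t)\|_{\mathcal H}+\|\phi\|_{L^8(\R^{1+3})}+\|\phi\|_{L^4(\R;L^{12})} \]
is bounded in terms of $g$ and the norm of the data. There exist free waves $\phi^\pm$ such that
\[ \|(\phi-\phi^\pm,\phi_t-\phi^\pm_t)(t)\|_{\mathcal H}\longrightarrow0\quad\text{as }t\to\pm\infty. \]
\end{theorem}

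\begin{proof}
Suppose first that the data are smooth and compactly supported. Since $\dot H^1\cap\dot H^2\subset L^6\cap L^\infty$, their norm bounds both $E$ and $\|\phi^{(0)}\|_{L^\infty}$. By Theorem \ref{thm:global} we have $|\phi|\leq M$, where $M$ depends only on $g$ and on an upper bound for this norm. Let $\zeta$ be smooth, odd and non-decreasing, with $\zeta(s)=s$ for $|s|\leq M$ and $\zeta$ constant for $s\geq M+1$. Then $\phi$ also solves \eqref{eq} with the coefficient $g\circ\zeta$. This coefficient is bounded and satisfies the assumptions of Section \ref{sec:equation}, and the derivative of the corresponding nonlinearity is $O(s^4)$.

Theorem \ref{thm:polynomial}, \eqref{L4L12} and \eqref{difference} therefore apply, with constants depending on $g$ and $M$. With the same dependence,
\[ \|f(\phi)\|_{H^1}\la\|\phi\|_{L^{12}}^4\left(\|\phi\|_{L^6}+\|\nabla\phi\|_{L^6}\right)\la\|\phi\|_{L^{12}}^4\|(\phi,\phi_t)\|_{\mathcal H}. \]
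The energy inequality and Gr\"onwall's lemma now bound $(\phi,\phi_t)$ in $L^\infty(\R;\mathcal H)$, and so $f(\phi)$ in $L^1(\R;H^1)$.

General data are limits in $\mathcal H$ of smooth compactly supported data. By \eqref{difference} the corresponding solutions converge in the energy norm, uniformly in time, to a solution which inherits all these bounds. Since $f(\phi)\in L^1(\R;H^1)$, Duhamel's formula gives continuity in $\mathcal H$ and the existence of $\phi^\pm$. Finally, any solution in $C(\R;\mathcal H)$ is bounded and lies in $L^4_tL^{12}_x$ on compact time intervals, where \eqref{difference} gives uniqueness.
\end{proof}

\end{document}
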